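# Stability and convergence of first-order schemes for the Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The schemes of Lax–Friedrichs and Godunov are standard tools for computing shock waves in gases. For general discontinuous solutions of the full Euler system, the known theorems on their strong convergence assume a bound on the total variation of the numerical solution. In this paper, we prove that stability in the maximum norm is enough. If the data have small total variation and the numerical solution stays in a fixed small neighborhood of a constant state, then it converges in $L^1$ to the unique entropy solution of small variation. The schemes are fully discrete and unmodified, the mesh ratio is fixed, and the numerical total variation may be unbounded. The proof uses the Guermond–Popov structure of the numerical viscosity to establish a trace theorem for numerical solutions. The maximum norm bound is a hypothesis and is not proved here.

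**Key words.** Euler equations, artificial viscosity, generalized entropies, convergence, relative entropy

**MSC codes.** 35L65, 65M12, 76N15

## 1. Introduction

The one-dimensional motion of an inviscid gas is usually computed with a conservative scheme stabilized by numerical viscosity. For linear equations, a consistent and stable scheme converges. Whether this remains true in gas dynamics, in the presence of shocks, is an old question. For data of small total variation, convergence is known for vanishing viscosity [3] and for the semidiscrete upwind scheme [2]. The fully discrete case is described as a major open problem in [5]. One obstruction is that a shock can resonate with the grid. For some systems, this makes the numerical total variation arbitrarily large [1].

Three approaches have given partial answers. By compensated compactness, bounded numerical solutions of genuinely nonlinear $2\times2$ systems converge along subsequences [13, 14]. The full Euler system has too few entropies for that method, and its entropy waves can resonate with sound waves [20]. Relative entropy estimates do apply to the full system, but they give strong convergence only while the exact solution is Lipschitz continuous [7, 15]. Finally, convergence through shocks holds for $n\times n$ systems with a convex entropy if the numerical total variation is assumed to stay small [5, 6].

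We remove the assumption on the numerical total variation for the full Euler system. Our starting point is the viscous flux of Guermond and Popov (GP) [17], as developed for MHD by Dao, Lundgren, and Nazarov [12]. There, mass is diffused, the specific entropy is carried by the total mass flux including its diffusive part, and every generalized entropy $\rho\phi(s)$ satisfies a balance law. First-order schemes have the same structure. We use it to show that the entropy oscillations emitted by a numerical shock die out, and that what remains of them is negligible along sound paths.

The second ingredient is the contraction of shocks in a weighted relative entropy, up to a shift [16, 18]. It was combined with front tracking in [10], applied to the full Euler system in [8], and used for the barotropic inviscid limit in [9]. These works need either strong traces or exact viscous profiles, and uniqueness can fail without traces [19]. For $2\times2$ systems, Talamini [22] obtained traces from a Liouville theorem in a half-plane. We also use a half-plane Liouville argument, but it concerns Young measures and is proved differently. Together with the ergodic theorem, it replaces discrete shock profiles.

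The main result is Theorem 2.2, which is compared with earlier work in Table 1. It shows that maximum norm stability implies convergence in the small-data regime. It does not show that the schemes are stable, so unconditional convergence remains open.

Section 2 describes the equations and the schemes. Section 3 analyzes the numerical viscosity and contains the trace and contraction theorems. Convergence is proved in Section 4, and Section 5 concludes. Some algebraic inequalities are verified in Appendix A.

## 2. The Euler equations

Let $w=(\rho,\rho u,E)$, where $\rho$ is the *density*, $u$ the *velocity*, and $E$ the *total energy*. The Euler system is
$$
\partial_tw+\partial_xf(w)=0,\qquad f(w)=\big(\rho u,\ \rho u^2+p,\ (E+p)u\big). \tag{2.1}
$$
Here $E=\rho(u^2/2+e(v,s))$, with *specific volume* $v=1/\rho$ and *specific entropy* $s$. The *pressure* is $p=-e_v$, the *temperature* is $\theta=e_s$, and $c=\sqrt{-p_v}$.

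We work near a constant state $\bar w$. We assume that $e$ is smooth with positive definite Hessian, that $\theta>0$ and $p_{vv}>0$, and that $p$ is convex in $(v,s)$. The ideal gas $e=v^{1-\gamma}\exp(s)$ satisfies these assumptions for every $\gamma>1$.

The system is strictly hyperbolic, each field is genuinely nonlinear or linearly degenerate, and $-\rho s$ is a strictly convex entropy. It generates an $L^1$-Lipschitz semigroup $\mathcal S_t$ of entropy solutions. The domain $\mathcal D$ contains all functions in $\bar w+L^1$ of sufficiently small total variation [4].

**Theorem 2.1 (Uniqueness [6, Theorem 1.1]).** *Let $w:[0,T]\to\mathcal D$ be an $L^1$-continuous weak solution of (2.1) with $\partial_t(\rho s)+\partial_x(\rho us)\ge0$. Then $w(t)=\mathcal S_tw(0)$.*

### 2.1. The numerical schemes

Fix $\tau=\Delta t/\Delta x$ and consider
$$
\begin{aligned}
w_j^{n+1}&=w_j^n-\tau\big(F(w_j^n,w_{j+1}^n)-F(w_{j-1}^n,w_j^n)\big),\\
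F(w,w')&=\tfrac12\big(f(w)+f(w')\big)-\tfrac12\mathsf D(w,w')(w'-w).
\end{aligned}\tag{2.2}
$$
We identify $w^n$ with a piecewise constant function. Let $\lambda_i,r_i$ be the eigenvalues and eigenvectors of $f'(\bar w)$. We assume that the viscosity matrix $\mathsf D$ is continuous at $(\bar w,\bar w)$ and that
$$
\mathsf D(\bar w,\bar w)r_i=\alpha_ir_i,\qquad \alpha_i>0,\qquad|\lambda_i|\le\alpha_i<1/\tau . \tag{2.3}
$$
If $\tau\max|\lambda_i|<1$, this covers the local Lax–Friedrichs (Rusanov) scheme. It also covers the Godunov scheme when no $\lambda_i$ vanishes.

**Theorem 2.2 (Convergence).** *Assume (2.3). There are $\delta_0,\sigma_0>0$ such that, for all $T,R_0>0$, there is a function $\varrho$ with $\varrho(0+)=0$ and the following property. Let $w^0=\bar w$ outside $[-R_0,R_0]$ and $\operatorname{TV}w^0\le\sigma_0$. If*
$$
|w_j^n-\bar w|\le\delta_0\qquad\text{for all }j\text{ and }n\Delta t\le T, \tag{2.4}
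$$
*then*
$$
\max_{n\Delta t\le T}\|w^n-\mathcal S_{n\Delta t}w^0\|_{L^1}\le\varrho(\Delta x).
$$
*The same holds for the classical Lax–Friedrichs scheme $\mathsf D=\tau^{-1}\mathrm{Id}$ if $\tau\max|\lambda_i|<1$.*

### 2.2. Relative entropy in mass coordinates

Write $U=(v,u,s)$. Let $\mathcal K$ be the closed ball of radius $\delta$ about the state $\bar U$ corresponding to $\bar w$. In the mass coordinate $y$, smooth solutions satisfy $\partial_ta_k+\partial_yb_k=0$ for
$$
(a_k,b_k)_{k=1}^5=(v,-u),\ (u,p),\ (u^2/2+e,\ pu),\ (s,0),\ (s^2,0).
$$
Let $\mathcal P$ be the span of these pairs and of $(1,0)$ and $(0,1)$. For each fixed $U'$, it contains the relative entropy pair
$$
\begin{aligned}
\eta(U|U')&=\tfrac12(u-u')^2+e-e'+p'(v-v')-\theta'(s-s'),\\
q(U|U')&=(p-p')(u-u').
\end{aligned}
$$
The function $\eta(\cdot|U')$ is convex and comparable to $|U-U'|^2$.

Set $I=[-\bar c-\kappa,-\bar c+\kappa]$, with $\kappa>0$ small. A *1-shock* is a triple $(U_-,U_+,\lambda)$ with $U_-\ne U_+$ in $\mathcal K$, $\lambda\in I$, $\lambda[a_k]=[b_k]$ for $k\le3$, and $[s]\ge0$. Brackets denote the right value minus the left value. By the local theory of shock curves [4], its *strength* $[p]$ is positive. For a 1-shock with states $U_L,U_R$ and strength $\sigma$, define
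$$
\tilde\eta=\exp(K\sigma)\,\eta(\cdot|U_L)-\eta(\cdot|U_R),\qquad
\tilde q=\exp(K\sigma)\,q(\cdot|U_L)-q(\cdot|U_R). \tag{2.5}
$$

**Lemma 2.3.** *There is $K>0$ such that the following holds for each small $\kappa$ and all sufficiently small $\delta$.*

1. *There is a smooth $V:\mathcal K\to I$ with $V\tilde\eta-\tilde q\le0$.*
2. *Every 1-shock $(U_-,U_+,\lambda)$ has $\lambda$ in the interior of $I$, and*
$$\lambda\tilde\eta(U_-)-\tilde q(U_-)+\lambda\theta_R(s_+-s_-)\le0 .$$
3. *Let $U_1,U_2\in\mathcal K$ be the left and right states of a rarefaction with $|p_2-p_1|=\varepsilon$, and let $\lambda$ be its speed at $U_1$. Then, on $\mathcal K$,*
$$\lambda\big(\eta(\cdot|U_1)-\eta(\cdot|U_2)\big)-\big(q(\cdot|U_1)-q(\cdot|U_2)\big)\le C\varepsilon^2 .$$

These are versions of inequalities in [16] and [11]. A proof is given in Appendix A. The corresponding statements for 3-shocks follow from the reflection $(y,u)\mapsto(-y,-u)$.

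## 3. A Guermond–Popov type viscous structure

### 3.1. Generalized entropy balances

Let $G_j^n=|w_{j+1}^n-w_j^n|+|w_j^n-w_{j-1}^n|$.

**Lemma 3.1.** *Near $\bar w$, every smooth entropy pair $(S,Q)$ of (2.1) has a numerical flux $Q_{j+1/2}^n=Q(w_j^n)+O(|w_{j+1}^n-w_j^n|)$ such that*
$$
\pi_j^n:=S(w_j^{n+1})-S(w_j^n)+\tau(Q_{j+1/2}^n-Q_{j-1/2}^n)=O\big((G_j^n)^2\big).
$$
*For affine $S$ we have $\pi=0$. For $S=\rho s$ we can arrange that $\pi\ge G^2/C$.*

*Proof.* Let $\chi=S'\cdot f-Q$. Following Tadmor [21], take
$$Q_{j+1/2}=\tfrac12(S'_j+S'_{j+1})\cdot F_{j+1/2}-\tfrac12(\chi_j+\chi_{j+1}).$$
Then
$$
\pi_j^n=S(w_j^{n+1})-S(w_j^n)-S'_j\cdot(w_j^{n+1}-w_j^n)+\frac\tau2\sum_\pm\big([S']\cdot F-[\chi]\big)_{j\pm1/2}.
$$
Since $d\chi=f\cdot dS'$, the trapezoidal rule gives $[S']\cdot F-[\chi]=-\frac12[S']\cdot\mathsf D[w]+O(|[w]|^3)$. This proves the first two claims.

Now let $S=-\rho s$, and choose the $r_i$ orthonormal for $S''(\bar w)$. Let $x_{i,\pm}$ be the components of $[w]_{j\pm1/2}$, and set $k_i=\tau\alpha_i$, $l_i=\tau\lambda_i$. Up to an error that is $o(G^2)$ as the states approach $\bar w$, $\pi$ is the sum over $i$ of
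$$
\tfrac18\big((k-l)x_+-(k+l)x_-\big)^2-\tfrac k4(x_+^2+x_-^2)
\le-\tfrac{k(1-k)}4(x_+^2+x_-^2)-\tfrac{kl}4(x_+^2-x_-^2).
$$
The inequality is Cauchy–Schwarz with the weights $k\pm l\ge0$. The last term is a flux difference, which we absorb into $Q_{j\pm1/2}$. Since $0<k_i<1$, the claim follows. ∎

### 3.2. Viscous flows

We now rescale so that $\Delta x=1$ and follow the total mass flux.

**Definition 3.2.** Fix $M\ge1$. A *tuple* consists of functions $A_k,B_k,P_k$ of $(t,y)\in\mathbb R^2$, $1\le k\le5$, which are bounded by $M$ and $M$-Lipschitz, with $U:=(A_1,A_2,A_4)\in\mathcal K$ and $d:=P_4\ge0$. Set
$$
g(t,y)^2=\int_{t-M}^{t+M}\!\int_{y-M}^{y+M}d .
$$
The tuple is a *viscous flow* on a time interval if, on that interval,
$$
\partial_tA_k+\partial_yB_k=P_k,\qquad P_1=P_2=P_3=0,\qquad|P_5|\le Md, \tag{3.1}
$$
$$
|A_k-a_k(U)|+|B_k-b_k(U)|+|\partial_yU|\le Mg . \tag{3.2}
$$

By linearity, each $(a,b)\in\mathcal P$ has fields $(A,B)$, with constants represented by themselves. Its *flux through a curve* $y=\gamma(t)$ is $\int(\dot\gamma A-B)(t,\gamma(t))\,dt$. The fields of the relative entropy pair are denoted by $(A_{U'},B_{U'})$. Their divergence is $-\theta'd\le0$.

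**Lemma 3.3.** *There is $M$, depending only on the scheme, such that the following holds for each small $\delta$ and all sufficiently small $\delta_0$. A numerical solution as in Theorem 2.2 generates a viscous flow on $[0,N]$, where $N=T/\Delta x\ge1$. With $C_0=C_0(T,R_0)$, it satisfies*
$$
\int_{-M}^{N+M}\!\!\int_{\mathbb R}d\le C_0N, \tag{3.3}
$$
$$
\operatorname{TV}U(0,\cdot)\le C\sigma_0,\qquad\int g(0,y)\,dy\le C,\qquad A_{U'}\ge\eta(U|U'). \tag{3.4}
$$
*For $|y|\ge C_0N$, its fields are those of the constant state $\bar U$.*

*Proof.* We have $|w_j^{n+1}-w_j^n|\le CG_j^n$. Thus one step increases the total variation, and the distance from $\bar w$, by at most a fixed factor. In particular, by decreasing $\delta_0$, we may use any fixed number of steps beyond $T$.

On the cell $[n\tau,(n+1)\tau)\times[j,j+1)$, interpolate $S(w_j^n)$ and $S(w_j^{n+1})$ linearly in $t$. Interpolate $Q_{j\pm1/2}^n$ linearly in $x$. The resulting fields satisfy $\partial_tS^\sharp+\partial_xQ^\sharp=\pi/\tau$ in distributions. For the mass equation, call them $\rho^\sharp$ and $m^\sharp$. Note that $m^\sharp$ includes the numerical mass diffusion. The relation
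$$dy=\rho^\sharp dx-m^\sharp dt,\qquad y(0,0)=0,$$
defines a bi-Lipschitz change of variables.

For the Eulerian pair $(S,Q)=(\rho a_k,\rho ua_k+b_k)$, put
$$
A_k=S^\sharp/\rho^\sharp,\qquad B_k=Q^\sharp-m^\sharp A_k,\qquad P_k=\pi/(\tau\rho^\sharp).
$$
Then $S^\sharp dx-Q^\sharp dt=A_kdy-B_kdt$. Lemma 3.1 gives (3.1), with $P_4$ comparable to $G^2$.

Mollify all fields in $(t,y)$ with a fixed nonnegative kernel supported in the unit ball. This preserves (3.1) and gives the Lipschitz bounds. The left side of (3.2) is at most a constant times the largest $G_j^n$ within a fixed distance. This is at most $Mg$ if $M$ is large. Move the time origin to $M+1$, and extend the fields constantly in time outside $[-M,N+M]$.

The last assertion follows from the finite numerical propagation speed. Summing the balance for $\rho s$ then gives (3.3). The first two bounds in (3.4) hold because the variation is at most $C\sigma_0$ during a bounded number of initial steps. Finally, $U$ is a weighted average of nearby cell values $U_j^n$, and $A_{U'}$ is the same average of $\eta(U_j^n|U')$. Jensen's inequality gives the third bound. ∎

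### 3.3. Traces

Given viscous flows on $\mathbb R$ and scales $r_n\to\infty$, a superscript $n$ denotes evaluation at $(r_nt,r_ny)$. The sources $P_k^n$ and $d^n$ are also multiplied by $r_n$, so that (3.1) is preserved.

**Lemma 3.4.** *Suppose that $U^n$ generates a Young measure $\mu$, and that $d^n\to0$ in $L^1_{\rm loc}(\mathbb H)$ for an open half-plane $\mathbb H$. Let $(a,b)\in\mathcal P$. Then $(A^n,B^n)\rightharpoonup(\langle\mu,a\rangle,\langle\mu,b\rangle)$ on $\mathbb R^2$. On $\overline{\mathbb H}$ there is a Lipschitz potential $\Phi$ with*
$$d\Phi=\langle\mu,a\rangle dy-\langle\mu,b\rangle dt.$$
*If uniformly Lipschitz curves $\gamma_n$ converge uniformly on $[t_1,t_2]$ to a curve $\gamma$ in $\mathbb H$, then*
$$
\int_{t_1}^{t_2}(\dot\gamma_nA^n-B^n)(t,\gamma_n)\,dt\to\Phi(t,\gamma(t))\Big|_{t_1}^{t_2},\qquad\int_{t_1}^{t_2}g^n(t,\gamma_n)\,dt\to0 .
$$

*Proof.* The function $d^n\ge0$ is the divergence of a bounded field, so it is bounded in $L^1_{\rm loc}$. Hence $g^n\to0$ in $L^2_{\rm loc}$. Now (3.2) identifies the weak limits, and (3.1) shows that they are divergence free in $\mathbb H$.

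By Green's formula, the fluxes through $\gamma_n$ and $\gamma+\epsilon$ differ by $O(\epsilon)+o(1)$. Average over $0<\epsilon<\epsilon_0$, pass to the weak limit, and let $\epsilon_0\to0$. This gives the first limit. For the second, $\int g^n(t,\gamma_n)^2dt$ is at most a constant times the integral of $d^n$ over a neighborhood of $\gamma$. ∎

A *path* is a Lipschitz function $h:\mathbb R\to\mathbb R$ with $\dot h\in I$ almost everywhere. Let $\Omega$ be the set of all $\omega=(\text{tuple},h)$ with $h(0)=0$. It is compact and metrizable under locally uniform convergence. Moving the origin to $(t,h(t))$ defines a continuous flow $\Theta_t$ on $\Omega$.

**Theorem 3.5 (Traces).** *Let $\kappa$ and $\delta$ be small, depending only on $e$ and $\bar U$. Let $\mathbb P$ be a $\Theta$-invariant probability measure, carried by viscous flows on $\mathbb R$, with $\mathbb E\int d(0,y)\,dy<\infty$. Let $\mathcal B\subset\Omega$ be a Borel set with $\mathbb P(\mathcal B)>0$.*

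*Then there are $\omega_n\in\mathcal B$, $r_n\to\infty$, $\lambda\in I$, and $U_\pm\in\mathcal K$ such that $U^n\to U_\pm$ and $d^n\to0$ in $L^1_{\rm loc}(\{\pm(y-\lambda t)>0\})$.*

*Proof.* There are six steps. Steps (ii)–(v) concern the right side of the path. They use $P_4$ only through $|P_4|\le d$, so they also apply to the left side after the change $(t,y)\mapsto(-t,-y)$.

**(i) Time averages.** For an integrable function $\varphi$ on $\Omega$, let $\varphi^*$ be its conditional expectation on the invariant sets. By Birkhoff's theorem, almost surely
$$
\frac1n\int_{nt_1}^{nt_2}\varphi(\Theta_t\omega)\,dt\to(t_2-t_1)\varphi^*(\omega)\qquad\text{for all }t_1<t_2. \tag{3.5}
$$
We apply this to $\mathbf 1_{\mathcal B}$ and to a Borel version of $\dot h(0)$. For integers $R$, we also apply it to
$$
D_R=\int_{|y|>R}d(0,y)\,dy,\qquad\int_{\pm y>0}P_k(0,y)\,dy,\qquad(\dot hA_k-B_k)(0,R).
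$$
Put $\lambda=\dot h(0)^*\in I$ and $s_R=\lambda^{-1}\big((\dot hA_4-B_4)(0,R)\big)^*$. Finally, we apply it to
$$
\varphi_R=\big(\dot h(A_4-s_R)-B_4\big)(0,R),\qquad\varphi_{R,m}=\Big|\frac1m\int_0^m\varphi_R\circ\Theta_t\,dt\Big|,\quad m\in\mathbb N .
$$
Note that $\varphi_R^*=0$. By dominated convergence, almost surely $D_R^*\to0$ as $R\to\infty$ and $\varphi_{R,m}^*\to0$ as $m\to\infty$.

Fix $\omega$ with all these properties and with $\mathbf 1_{\mathcal B}^*(\omega)>0$. Rescale it with $r_n=n$. Since $h(t)=\lambda t+o(|t|)$ and $D_R^*\to0$, we have $d^n\to0$ in $L^1_{\rm loc}$ off the line $y=\lambda t$. Let $\mu$ be the Young measure of a subsequence. Write $\xi=y-\lambda t$ and $\mathbb H=\{\xi>0\}$.

**(ii) The entropy is constant in $\mathbb H$.** Let $Z\subset\mathbb H$ be a compact rectangle, $R$ a large even integer, and $\ell=\sqrt n$. Write the curve $y=h(t)+R$ as $t=t_R(y)$. The function $t_R$ is decreasing and bi-Lipschitz.

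For $(t,y)\in nZ$, integrate $\partial_tA_4+\partial_yB_4=d$ over the tube $\{y<y'<y+\ell,\ t_R(y')<t'<t\}$. Since $b_4=0$, (3.2) gives
$$
\begin{aligned}
|s(t,y)-s_R|\le{}&\frac1\ell\Big|\int_{t_R(y+\ell)}^{t_R(y)}\varphi_R(\Theta_{t'}\omega)\,dt'\Big|+\frac M\ell\sum_{y'\in\{y,y+\ell\}}\int_{t_R(y')}^tg(t',y')\,dt'\\
&+\frac1\ell\iint_{\rm tube}d+2M\int_y^{y+\ell}g(t,y')\,dy' .
\end{aligned}
$$
All tubes lie in $\Sigma=\{|t|\le Cn,\ h(t)+R<y<Cn\}$. With $\epsilon=D_{R/2}^*+o(1)$, we have
$$
\iint_\Sigma(d+g^2)\le Cn\epsilon,\qquad\iint_\Sigma g\le Cn^{3/2}\epsilon^{1/2}.
$$
Average the estimate over $nZ$. The four terms contribute at most
$$
C\varphi_{R,m}^*+\frac{Cm}\ell+o(1),\qquad\frac{C\sqrt{n\epsilon}}\ell,\qquad C\epsilon,\qquad\frac{C\ell\sqrt\epsilon}{\sqrt n},
$$
respectively. Letting $n\to\infty$ and then $m\to\infty$, we obtain
$$\limsup_n\|s^n-s_R\|_{L^1(Z)}\le C_Z(D_{R/2}^*)^{1/2}.$$
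Hence $s_R$ converges to a constant $s_+$. In $\mathbb H$, the measure $\mu$ is therefore carried by $\mathcal K_+=\mathcal K\cap\{s=s_+\}$.

**(iii) Boundary values.** Regard the potential of a pair $(a,b)$ as a function of $(t,\xi)$, with $\Phi(0,0)=0$. Then
$$\Phi_\xi=\langle\mu,a\rangle,\qquad\Phi_t=\langle\mu,\lambda a-b\rangle.$$
Apply Green's formula between the rescaled path and the line $\xi=\epsilon$. By (3.5), the flux through the path and the enclosed source both converge to multiples of the elapsed time. The source beyond the line is negligible because $D_R^*\to0$. Letting $\epsilon\to0$ gives $\Phi(t,0)=Jt$ for a constant $J$. Thus $|\Phi-Jt|\le C\xi$.

Choose $T_m\to\infty$, the same for both sides, such that
$$
\nu=\lim_m\frac1{T_m}\int_0^{T_m}\!\!\int_0^\infty\exp(-\xi)\,\mu_{t,\xi}\,d\xi\,dt
$$
exists weakly. It is a probability measure on $\mathcal K_+$. Denote this weighted time average by $\operatorname{Av}$. Integration by parts gives
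$$
J=\langle\nu,\lambda a-b\rangle,\qquad\operatorname{Av}(\Phi-Jt)=\langle\nu,a\rangle . \tag{3.6}
$$

**(iv) A constraint on $\nu$.** We claim the following:

*If $\langle\nu,a\rangle=\langle\nu,b\rangle=0$, then no Lipschitz function $V:\mathcal K\to\mathbb R\setminus\{0\}$ satisfies $Va-b>0$ throughout $\mathcal K_+$.*

Suppose that such a $V$ exists. By (ii), the generalized entropy pair $((s-s_+)^2,0)$ has zero potential. Since $V$ has one sign, we can add a multiple of this pair to $(a,b)$ so that $Va-b\ge2c_0>0$ on all of $\mathcal K$. This does not change $\Phi$.

Solve $\dot\gamma_n=V(U^n(t,\gamma_n))$ through a given point of $\mathbb H$, and pass to a locally uniform limit. By (3.2) and Lemma 3.4, $\Phi$ increases at rate at least $2c_0$ along the limit curve while it stays in $\mathbb H$. All these curves have a common speed bound. For small $\epsilon$, both functions $\Phi\pm\epsilon\xi$ therefore increase along them at rate at least $c_0$.

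By (3.6), $J=0$, $|\Phi|\le C\xi$, and $\operatorname{Av}(\Phi\pm\epsilon\xi)=\pm\epsilon$. Hence, for some $L=L(\epsilon)$, the strip $0<\xi\le L$ contains arbitrarily late points where $\Phi+\epsilon\xi>0$. It also contains arbitrarily late points where $\Phi-\epsilon\xi<0$. Choose a point of the first kind at time $t_1$, and one of the second kind at a much later time $t_2$.

On the forward curve from the first point and the backward curve from the second, respectively,
$$
\Phi+\epsilon\xi>c_0(t-t_1),\qquad\Phi-\epsilon\xi<-c_0(t_2-t).
$$
Neither curve can reach $\xi=0$, where both functions vanish. Since $|\Phi|\le C\xi$, the first curve has $\xi>L$ at time $t_2$, and the second has $\xi>L$ at time $t_1$. So they cross. At the crossing point,
$$
c_0(t_2-t_1)<2\epsilon\xi\le2\epsilon\big(L+C(t_2-t_1)\big).
$$
This is impossible if $\epsilon$ is small and $t_2-t_1$ is large. The claim follows.

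**(v) $\nu$ is a Dirac mass.** In this step, constants depend only on $e$ and $\bar U$. Let $U_0$ be the mean of $\nu$, and evaluate $c$ and $p_{vv}$ at $U_0$. Put
$$\hat v=v-v_0,\quad\hat u=u-u_0,\quad\hat p=p-p(U_0),\quad r^2=\hat v^2+\hat u^2,\quad X=\langle\nu,r^2\rangle.$$
For either sign, and with $k_0=3c^3/p_{vv}$, consider the pair
$$
a=\eta(\cdot|U_0)+k_0(\pm\hat u-c\hat v),\qquad b=q(\cdot|U_0)+k_0(\pm\hat p+c\hat u).
$$
On $\mathcal K_+$, Taylor expansion gives
$$
\pm b-ca=\frac c2\big(3c^2\hat v^2-(\hat u\pm c\hat v)^2\big)+O(r^3). \tag{3.7}
$$
The quadratic form is negative definite on the line $\pm\hat u=c\hat v$. It is therefore at most $C(\pm\hat u-c\hat v)^2-r^2/C$.

Let $a_0=a-\langle\nu,a\rangle$ and $b_0=b-\langle\nu,b\rangle$. Since $k_0(\pm\hat u-c\hat v)=a_0+O(X+r^2)$, we obtain
$$\pm b-ca\le C_1(a_0^2+X^2)\quad\text{on }\mathcal K_+.$$
For small $\delta$, the function $V=\pm(c+C_1a_0)$ has no zero on $\mathcal K$. On $\mathcal K_+$ it satisfies
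$$
V\cdot(\pm a_0)-(\pm b_0)\ge\langle\nu,\pm b-ca\rangle-C_1X^2 .
$$
By (iv), the right side cannot be positive. Adding the results for the two signs and using (3.7), we find
$$
2c^2\langle\nu,\hat v^2\rangle\le\langle\nu,\hat u^2\rangle+C\delta X . \tag{3.8}
$$

Next, let $\Phi^1$ and $\Phi^2$ be the potentials of $(\hat v,-\hat u)$ and $(\hat u-\lambda\hat v,\ \hat p+\lambda\hat u)$. The fields of these pairs are divergence free, so the div–curl lemma gives
$$
\langle\mu,\hat u^2+\hat v\hat p\rangle=\Phi^1_t\Phi^2_\xi-\Phi^1_\xi\Phi^2_t .
$$
By (3.6), $\Phi^1(t,0)=0$ and $|\Phi^1|\le C\xi$. Integrating the Jacobian by parts, we obtain
$$\langle\nu,\hat u^2+\hat v\hat p\rangle=-\operatorname{Av}(\Phi^1\Phi^2_t).$$
The two factors satisfy
$$
|\Phi^2_t|=|\langle\mu,\hat p+\lambda^2\hat v\rangle|\le C(\delta+\kappa)\langle\mu,|\hat v|\rangle,
$$
$$
\int_0^\infty\exp(-\xi)(\Phi^1)^2d\xi\le4\int_0^\infty\exp(-\xi)(\Phi^1_\xi)^2d\xi .
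$$
The second bound follows from one integration by parts. By Cauchy–Schwarz and $\hat p=-c^2\hat v+O(r^2)$,
$$
\langle\nu,\hat u^2\rangle\le c^2\langle\nu,\hat v^2\rangle+C(\delta+\kappa)X . \tag{3.9}
$$
Together, (3.8) and (3.9) give $X\le C(\delta+\kappa)X$. Hence $X=0$, and $\nu$ is the Dirac mass at a state $U_+$. The left side gives a state $U_-$ in the same way.

**(vi) Choice of $\omega_n$.** By (v) and averaging over $t_m\in[0,T_m]$, there are times $t_m$ such that
$$
\sum_\pm\iint_{\pm\xi>0}\exp(-|t-t_m|-|\xi|)\,\langle\mu,|U-U_\pm|\rangle\,d\xi\,dt\to0 .
$$
For fixed $m$, (3.5) and $\mathbf 1_{\mathcal B}^*>0$ provide times $t'=nt_m+o(n)$ with $\Theta_{t'}\omega\in\mathcal B$. Moreover, $h(t')=\lambda nt_m+o(n)$. A diagonal sequence of these elements, with scales $n=n(m)$ large, has the required properties. ∎

### 3.4. Contraction of shocks

Fix a 1-shock with states $U_L,U_R$ and strength $\sigma$. Let $(\tilde A,\tilde B)$ be the fields of the pair (2.5). The *cost* of a path, with window $W$, is
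$$
\mathcal C_W(h;t_1,t_2)=\int_{t_1}^{t_2}\Big((\dot h\tilde A-\tilde B)(t,h)-\exp(K\sigma)\theta_L\int_{h-W}^hd\,dy-\theta_R\int_h^{h+W}d\,dy\Big)dt .
$$
It is the contribution to the weighted relative entropy of a shock placed on $h$.

**Theorem 3.6 (Contraction up to a shift).** *Given the shock, $M$, $C_0$, and $\beta>0$, there are $W$ and $N_0$ with the following property. Consider a viscous flow on $[0,N]$, $N\ge N_0$, satisfying (3.3). Through every point $(t_0,y_0)$ with $t_0\in[0,N]$ there is a path $h$ such that*
$$\mathcal C_W(h;t_0,t)\le\beta N\qquad\text{for all }t\in[t_0,N].$$

*Proof.* It suffices to obtain the bound $C\beta N$ with $C$ independent of $\beta$. Call $(t,y)$ *$W$-good* if there are $\lambda'\in I$ and $r\in[1,W]$ with the following property: every segment of slope $\lambda'$ and duration $r$ starting at $(t,y')$, $|y'-y|\le2M$, has $\mathcal C_W<\beta r$.

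**(i) Most points of every path are good.** We claim that, for each $\beta'>0$, there are $W$ and $N_0$ such that every path is at $W$-good points outside a set of times in $[0,N]$ of measure at most $\beta'N$.

Otherwise there are counterexamples $\omega_i$ with $W_i,N_i\to\infty$. Let $\mathbb P$ be a weak limit of the laws of $\Theta_t\omega_i$, with $t$ uniform in $[0,N_i]$. It is invariant and carried by viscous flows on $\mathbb R$. By lower semicontinuity, $\mathbb E\int d(0,y)\,dy\le C_0$.

The sets $\mathcal B_W\subset\Omega$ on which the origin is not $W$-good are closed and decrease with $W$. Hence $\mathcal B=\bigcap_W\mathcal B_W$ has $\mathbb P(\mathcal B)\ge\beta'$.

Apply Theorem 3.5. In the limit, (3.1) gives $\lambda[a_k]=[b_k]$ for $k\le3$. It also shows that $d^n$ converges to the measure $-\lambda[s]\,dt$ on the line, so $[s]\ge0$. There are two cases.

- If $U_-=U_+$, choose $\lambda'\in I\setminus\{\lambda\}$ close to the speed $V(U_-)$ of Lemma 2.3(1).
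- Otherwise $(U_-,U_+,\lambda)$ is a 1-shock. Choose $\lambda'<\lambda$ close to $\lambda$.

Take $r=W=r_n$. Lemma 3.4 applies to the rescaled segments away from their initial points, and the flux integrand is bounded. In the second case, the line lies in the right-hand window. By lower semicontinuity of measures on open sets, in both cases
$$
\limsup_n\ r_n^{-1}\mathcal C_{r_n}\le\lambda'\tilde\eta(U_-)-\tilde q(U_-)+\lambda\theta_R[s],
$$
uniformly in $|y'|\le2M$. By Lemma 2.3, the right side is less than $\beta$ for a suitable $\lambda'$. This contradicts $\omega_n\in\mathcal B$.

**(ii) Finitely many paths capture the rough points.** Call a point *rough* if $g>\beta$ there. Select paths $h_1,h_2,\dots$ for as long as possible, subject to one rule. Each new path must spend a time greater than $\beta N$ in $[0,N]$ at rough points that are more than $2M$ away, in $y$, from all earlier paths.

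At each time, the squares defining $g$ at the counted points are disjoint. By (3.3), the number $k$ of selected paths satisfies $k\beta^3N\le2MC_0N$. Choose $W$ and $N_0$ from (i) with $\beta'=\beta^4/(2MC_0)$.

Now consider any path. Outside a set of times of measure $2\beta N$, each of its rough points lies within $2M$ of a $W$-good point at the same time.

**(iii) Construction of $h$.** Call a point *usable* if some segment starting there, with slope in $I$ and duration $r\in[1,W]$, has $\mathcal C_W\le\beta r$. The usable points form a closed set.

From $(t_0,y_0)$, follow $\dot h=V(U(t,h))$ until the first usable point. Then follow the corresponding segment, and repeat. There are finitely many switches before time $N$, because each segment lasts at least one unit.

Completed segments cost at most $\beta N$ in total. An unfinished segment costs at most $CW$. On the other portions, the integrand is at most $Cg$ by Lemma 2.3(1) and (3.2). These portions contain no usable points, so by (ii) they are rough for a time at most $2\beta N$. The total cost is at most $C\beta N+CW$. Increasing $N_0$ completes the proof. ∎

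## 4. Convergence analysis

### 4.1. Approximation by functions of small variation

As in [10], we compare the flow with a front tracking function whose shocks are shifted. To bound the number of interactions, we round all wave strengths to a lattice.

**Theorem 4.1 (Asymptotic variation bound).** *Let $\sigma_0$ be small. For every small $\varepsilon>0$ and all sufficiently large $N$, the flows of Lemma 3.3 have the following property. For each $t\in[0,N]$ there is a step function $\psi$ with $\psi(-\infty)=\bar U$ and*
$$
\operatorname{TV}\psi\le C\sigma_0,\qquad\frac1N\int_{|y|\le C_0N}A_{\psi(y)}(t,y)\,dy\le C'\sqrt\varepsilon .
$$
*The constants are independent of $\varepsilon$ and $N$, and only $C'$ depends on $T$ and $R_0$.*

*Proof.* **(i) Configurations.** A *configuration* is a finite ordered list of fronts, each with a position, a family, and a signed strength $\alpha$. For families 1 and 3, $|\alpha|$ is the pressure jump, with $\alpha>0$ for shocks. For contacts, $\alpha=[s]$. Starting from $\bar U$ on the left, the Lax wave curves determine a step function $\psi$.

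Two fronts *approach* if the left one has the larger family, or if they have the same acoustic family and at least one is a shock. The Glimm functional is
$$
\Upsilon=\sum|\alpha|+C_2\sum_{\rm approaching}|\alpha\alpha'| .
$$
We use Glimm's interaction estimates [4]. Replace two adjacent approaching fronts $\alpha,\alpha'$ by the three waves of their Riemann problem. Each outgoing strength equals the sum of the incoming strengths of its family, up to $O(|\alpha\alpha'|)$. If $C_2$ is large and $\Upsilon$ is small, then $\Upsilon$ decreases by at least $|\alpha\alpha'|$.

Define the weight
$$
\Lambda(y)=\exp\Big(K\Big(\sum_{\text{1-shocks right of }y}\alpha+\sum_{\text{3-shocks left of }y}\alpha+C_3\Upsilon\Big)\Big).
$$
Across a shock it has the ratio required in (2.5), or in its reflection. It does not jump at other fronts. For $C_3$ large, it does not increase anywhere when two coinciding fronts are resolved. Set
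$$
\mathcal E=\frac1N\int_{-\infty}^{L(2N-t)}\Lambda(y)A_{\psi(y)}(t,y)\,dy\ge0,\qquad\mathcal F=\mathcal E+\sqrt\varepsilon\,\Upsilon .
$$
We take $L>C_0$ so large that all fronts below stay in $|y|<LN/2$, and that $|q(\bar U|U')|\le L\eta(\bar U|U')$ on $\mathcal K$. The moving endpoint then makes a nonpositive contribution to $d\mathcal E/dt$.

A configuration is *quantized* if all strengths are nonzero multiples of $\varepsilon$ and all rarefaction fronts have strength $-\varepsilon$. It has at most $\Upsilon/\varepsilon$ fronts. Splitting a rarefaction into coinciding pieces does not change $\psi$, $\Upsilon$, or $\Lambda$.

**(ii) Initial configuration.** Sweep from the left. Whenever $|U(0,y)-\psi|$ reaches $C_4\varepsilon$, insert the Riemann waves joining $\psi$ to $U(0,y)$, with strengths rounded to $\varepsilon\mathbb Z$. For $C_4$ large, this reduces the distance to at most $C_4\varepsilon/2$. Hence there are at most $C\sigma_0/\varepsilon$ insertions. By (3.2) and (3.4),
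$$\Upsilon\le C\sigma_0,\qquad\mathcal E\le C'\varepsilon^2+o(1).$$
Here and below, $o(1)$ refers to $N\to\infty$ with $\varepsilon$ fixed.

**(iii) Interactions.** Suppose that two adjacent approaching fronts $\alpha,\alpha'$ of a quantized configuration coincide. Resolving them does not increase $\mathcal E$, and it decreases $\Upsilon$ by at least $|\alpha\alpha'|\ge\varepsilon^2$.

Round the three outgoing strengths randomly and independently to neighboring points of $\varepsilon\mathbb Z$, preserving their means. Each lies within $C|\alpha\alpha'|$ of the lattice, so each variance is at most $C\varepsilon|\alpha\alpha'|$.

No strength changes sign inside the rounding cube. Thus $\Upsilon$ is affine in each strength, and its mean is unchanged. On the cube, $\mathcal E$ has second derivatives bounded by $C'$. Indeed, each wave map further to the right differs from the identity in $C^2$ by at most a constant times its strength, and $A_{U'}$ is smooth in $U'$. The mean of $\mathcal E$ therefore increases by at most $C'\varepsilon|\alpha\alpha'|$.

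Some rounding consequently gives a quantized configuration for which $\mathcal F$ has decreased by at least
$$
(\sqrt\varepsilon-C'\varepsilon)|\alpha\alpha'|\ge\tfrac12\varepsilon^{5/2}. \tag{4.1}
$$

**(iv) Evolution.** For fixed $\varepsilon$, only finitely many shocks occur in quantized configurations with small $\Upsilon$. Apply Theorem 3.6 and its reflection to all of them, with $\beta=\varepsilon^4$. The cost decreases with $W$, so a common $W$ can be used.

We proceed in cycles. At the start $t_0$ of a cycle, move the fronts by $O(\sqrt N/\varepsilon)$, keeping their order, so that they are at least $\sqrt N$ apart. This changes $\mathcal E$ by $o(1)$. Shocks then follow the paths of Theorem 3.6. Contacts stay fixed, and each rarefaction front moves with the characteristic speed of its left state.

Each starting point can be chosen in an interval of length $\sqrt N$. By (3.3) and Cauchy–Schwarz, we can therefore arrange that $\int g\,dt\le C'N^{3/4}$ along each contact and rarefaction front.

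The distance between neighbors that do not approach never decreases. Stop at time $N$, or when two approaching neighbors first come within $2W$. Until then, the shock windows are disjoint. The dissipation outside them has a favorable sign. At a contact, the two relative entropy fluxes $q$ coincide. Integrating the relative entropy balances between the fronts, and using Lemma 2.3(3), gives
$$
\mathcal E(t)-\mathcal E(t_0)\le\frac{C'}\varepsilon\Big(\beta+N^{-1/4}+\varepsilon^2\frac{t-t_0}N\Big).
$$
If the cycle stops before $N$, move the two fronts together at cost $o(1)$ and apply (iii).

For large $N$, the increase of $\mathcal F$ in one cycle, before the interaction, is at most $C'\varepsilon(t-t_0)/N+\varepsilon^{5/2}/4$. By (4.1), after $k$ interactions,
$$
0\le\mathcal F\le C\sigma_0\sqrt\varepsilon+C'\varepsilon-\tfrac14k\varepsilon^{5/2}.
$$
In particular, $\Upsilon\le C\sigma_0+C'\sqrt\varepsilon$ stays small, which justifies the construction by induction. The number of interactions is bounded, so time $N$ is reached. The bound on $\mathcal F$ and $\Lambda\ge1$ give the theorem. ∎

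### 4.2. Proof of Theorem 2.2

We first fix $M$, $K$, and $\kappa$, then $\delta$, and finally $\delta_0$ and $\sigma_0$. It suffices to show that every sequence of numerical solutions satisfying the hypotheses, with $\Delta x\to0$, has a subsequence along which the error tends to zero.

Recall that $A_{U'}$ is a local average of the values $\eta(U_j^n|U')$. The map $x\mapsto y$ is increasing and bi-Lipschitz, so it preserves total variation. By Theorem 4.1 and Fubini's theorem, each block of a fixed number of consecutive steps contains a step $n$ with
$$
\operatorname{dist}_{L^1}(w^n,\mathcal D')\le C'\varepsilon^{1/4}+o(1). \tag{4.2}
$$
Here $\mathcal D'$ is the set of functions of variation at most $C\sigma_0$ that equal $\bar w$ outside a fixed bounded interval. It is compact in $\bar w+L^1$, and it lies in $\mathcal D$ if $\sigma_0$ is small. By (2.2),
$$\|w^{n+1}-w^n\|_{L^1}\le C\operatorname{dist}_{L^1}(w^n,\mathcal D')+C\Delta x.$$
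Since also $w^0\in\mathcal D'$, (4.2) holds for every $n\Delta t\le T$, with a larger $C'$. As $\varepsilon$ is arbitrary, the distance tends to zero uniformly in $n$.

The conservation form makes the numerical solutions asymptotically equicontinuous in time as distributions. Together with the compactness of $\mathcal D'$, this gives a subsequence converging in $L^1$, uniformly in time, to a continuous map $w:[0,T]\to\mathcal D'$.

We pass to the limit in (2.2) and in the entropy inequality of Lemma 3.1. The limit is a weak solution satisfying the entropy inequality. By Theorem 2.1, $w(t)=\mathcal S_tw(0)$. Since $w^0\to w(0)$ and the semigroup is Lipschitz, the error tends to zero.

It remains to treat the classical Lax–Friedrichs scheme. Its two staggered grids decouple. For $k=0,1$, the values $z_i^n=w_{2i+k-n}^n$ satisfy
$$
z_i^{n+1}=z_i^n-\frac\tau2\big(\tilde f(z_i^n)-\tilde f(z_{i-1}^n)\big),\qquad\tilde f(w)=f(w)+w/\tau .
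$$
The Galilean change $u\mapsto u+1/\tau$ is linear in $w$. It turns this into the upwind scheme for (2.1), with mesh ratio $\tau/2$ and eigenvalues in $(0,2/\tau)$. That scheme satisfies (2.3), with $\alpha_i$ equal to these eigenvalues. The initial data on each grid differ from $w^0$ by $O(\Delta x)$ in $L^1$. Applying the result to both grids completes the proof. ∎

## 5. Summary and conclusion

We have shown that, for the full Euler system with data of small variation, the schemes of Section 2.1 converge through shocks whenever they satisfy the maximum norm bound (2.4). Growth of the numerical total variation alone cannot prevent convergence. The GP structure is used twice: diffusion along the total mass flux removes entropy oscillations, and a generalized entropy controls the entropy along sound paths.

**Table 1.** Summary: strong convergence of fully discrete schemes.

| Reference | System | Bound on the numerical solution | Shocks | Conclusion |
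|---|---|---|---|---|
| [13, 14] | $2\times2$ | maximum norm (proved for isentropic gases) | yes | a subsequence converges |
| [7] | with convex entropy | maximum norm | no | error estimate |
| [5, 6] | with convex entropy | small total variation (assumed) | yes | convergence to $\mathcal S_tw^0$ |
| Theorem 2.2 | full Euler | small oscillation (assumed) | yes | convergence to $\mathcal S_tw^0$ |

The threshold $\delta_0$ is independent of the data, the mesh, and the final time, and (2.4) can be monitored during a computation. We have not proved (2.4) a priori, and the argument gives no explicit rate $\varrho$.

## Appendix A. Proof of Lemma 2.3

All constants below are independent of $K\ge1$, provided that $K\delta$ is small.

**Expansions.** Let $-j$ be the speed of the shock $(U_L,U_R)$. Regard $v$ and $\theta$ as functions of $(p,s)$, so that $v_p=-c^{-2}$ and $v_s=\theta_p$. Evaluate $c$ and $G_0=cv_{pp}/2>0$ at $U_L$. For a state $U$, put
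$$
x=p-p_L,\qquad z=(u-u_L+x/c,\ s-s_L),\qquad r=|x|+|z|+\sigma .
$$
There is a positive definite quadratic form $H$ such that
$$
(q+c\eta)(U|U_L)=H(z)+O(|U-U_L|^3). \tag{A.1}
$$
The classical weak shock relations are
$$
[u]=-\sigma/j,\qquad j^{-2}=c^{-2}-\tfrac12v_{pp}\sigma+O(\sigma^2),\qquad j\theta_R[s]=\tfrac16G_0\sigma^3+O(\sigma^4). \tag{A.2}
$$
The definitions and the jump conditions give
$$
\eta(U|U_L)-\eta(U|U_R)=[u](u-u_L)-\sigma(v-v_L)+[\theta](s-s_L)-\eta(U_L|U_R),
$$
$$
(q+j\eta)(U|U_L)-(q+j\eta)(U|U_R)=-j\sigma\Big(\frac x{j^2}+v-v_L-\frac{[\theta]}\sigma(s-s_L)\Big)-j\theta_R[s].
$$
Expand $v$ and use $[\theta]/\sigma=v_s+O(\sigma)$. Since $K\sigma\le\exp(K\sigma)-1\le2K\sigma$, we obtain
$$
\tilde\eta/\sigma=(2x-\sigma)/c^2+O(|z|+Kr^2), \tag{A.3}
$$
$$
(\tilde q+j\tilde\eta)/\sigma\ge KH(z)+G_0\big(\sigma^2/12-(x-\sigma/2)^2\big)-C(r|z|+Kr^3). \tag{A.4}
$$

**Part 1.** Take $V=-j-C_5\tilde\eta/\sigma$. For a large fixed $C_5$, (A.3) and (A.4) give
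$$
(\tilde q-V\tilde\eta)/\sigma\ge KH(z)+G_0\big(\sigma^2/12+(x-\sigma/2)^2\big)-C(r|z|+Kr^3).
$$
We have $Cr|z|\le KH(z)/2+Cr^2/K$. Thus the right side is nonnegative if $K$ is large and $K\delta$ is small. Moreover, $V=-\bar c+O(\delta)$ lies in $I$.

**Part 2.** Let $\sigma'$ be the strength of $(U_-,U_+)$ and write $\lambda=-j'$. This speed is $-\bar c+O(\delta)$, so it lies in the interior of $I$. Let $\Gamma$ be the quantity to be estimated. Let $x,z$ refer to $U_-$, and put $\zeta=|x|+|z|+|\sigma'-\sigma|$.

Suppose first that $\zeta\le\epsilon_1\sigma$. By the jump conditions,
$$
\Gamma=-\exp(K\sigma)(q+j'\eta)(U_-|U_L)+(q+j'\eta)(U_+|U_R).
$$
Let $x_+,z_+$ be the corresponding coordinates of $U_+$ relative to $U_R$. The smoothness of the shock curve and (A.2) give
$$x_+=x+\sigma'-\sigma,\qquad z_+=z+O(\sigma\zeta),\qquad j'=j+O(\zeta).$$
Also, $j-c_L$ and $c_R-j$ are at least $\sigma/C$. Applying (A.1) at both $U_L$ and $U_R$ yields
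$$
\Gamma\le-K\sigma H(z)-\sigma\zeta^2/C+C(\sigma\zeta|z|+\sigma^2\zeta^2+\zeta^3).
$$
Fix $\epsilon_1$ small, independently of $K$. Then $\Gamma\le0$ for $K$ large and $\delta$ small.

Suppose next that $\zeta>\epsilon_1\sigma$. Include $\sigma'$ in $r$, so that $r\le C\zeta/\epsilon_1$, and put $m=x+(\sigma'-\sigma)/2$. By (A.2) for both shocks,
$$j'-j=c^2G_0m+O(|z|+r^2).$$
Insert this and (A.2)–(A.4) into
$$\Gamma=-(\tilde q+j\tilde\eta)(U_-)-(j'-j)\tilde\eta(U_-)-j'\theta_R(s_+-s_-).$$
The result is
$$
\Gamma\le-K\sigma H(z)-G_0\sigma m^2-\frac{G_0}{12}(\sigma'-\sigma)^2(\sigma+2\sigma')+C\sigma(r|z|+Kr^3)+Cr\sigma'^3 .
$$
Since $\sigma'^3\le C\sigma^3+C\sigma'(\sigma'-\sigma)^2$, this gives
$$\Gamma\le-\sigma\zeta^2/C+C\sigma r^2(K^{-1}+K\delta).$$
The right side is nonpositive if $K$ is large and $K\delta$ is small.

**Part 3.** Across the rarefaction, $[u]>0$. Up to $O(\varepsilon^2)$, we have $[p]=\lambda[u]$ and $\lambda[\theta]=p_s[u]$, where $p$ is again a function of $(v,s)$. Since $\lambda^2=-p_v(U_1)$, the expression to be estimated equals
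$$
-[u]\big(p-p_1-p_v(U_1)(v-v_1)-p_s(U_1)(s-s_1)\big)+O(\varepsilon^2).
$$
The first term is nonpositive because $p$ is convex. ∎
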